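\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{num}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bU}{\mathbb U}
\newcommand{\bX}{\mathbb X}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oA}{\overline{\cA}}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
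\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Algebraic classes on the very general abelian variety]
{The algebraic classes on the very general\\ principally polarized abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section*{Introduction}

Principally polarized abelian varieties (ppavs) of small dimension can be described by curves, and each such description produces algebraic cycles which are not intersections of theta divisors. Let $(A,\Theta)$ be a very general complex ppav of dimension $g$. Its integral Hodge classes of codimension $k$ are the multiples of the minimal class $\theta_k:=[\Theta]^k/k!$. For $0<k<g$, let $m_k(g)$ be the least positive integer such that $m_k(g)\cdot\theta_k$ is algebraic. Then $m_k(g)$ divides $k!$, with equality precisely when all algebraic classes of codimension $k$ are multiples of $[\Theta]^k$.

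Jacobians give $m_2(3)=1$, and Prym varieties show that $m_3(4)$ and $m_4(5)$ divide $2$. Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO} proved that the general ppav of dimension $6$ is a Prym-Tyurin variety of exponent $6$, so that $m_5(6)$ divides $6$. Engel, de Gaay Fortman and Schreieder \cite{EGFS1, EGFS2} showed that these bounds are optimal, and thereby disproved the integral Hodge conjecture for abelian varieties. In arbitrary dimension, Engel and Schreieder \cite{ES} proved that every prime $p\le (k+1)/2$ divides $m_k(g)$. This leaves $m_k(g)$ between $e^{(1/2+o(1))k}$ and $k!$, and it leaves open whether any prime $p>g/2$ ever occurs. For $g\le 6$ none does.

Our main result determines $m_k(g)$ at all but the small primes, in all but the last $O(\sqrt g)$ codimensions.

\begin{theorem}\label{thm1}
Set $w:=11\sqrt k+24$ and assume $g\ge k+w$. Then $k!/m_k(g)$ has no prime factor larger than $w$. In other words, after inverting the primes $p\le w$, the algebraic classes of codimension $k$ on a very general ppav of dimension $g$ are exactly the multiples of $[\Theta]^k$.
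\end{theorem}

For arbitrary primes and codimensions we obtain a lower bound.

\begin{theorem}\label{thm2}
For every prime $p$ and all $0<k<g$, one has
$$v_p\bigl(m_k(g)\bigr)\ \ge\ \min\Bigl\{g-k,\ \Bigl\lfloor \frac{k-10\sqrt k-24}{p}\Bigr\rfloor\Bigr\}.$$
\end{theorem}

\begin{corollary}\label{cor1}
Fix $0<\alpha\le1$. If $g-k\ge k^{\alpha}$, then $m_k(g)\ge (k!)^{\alpha-o(1)}$ as $k\to\infty$. For fixed $d\ge1$, one has $\log m_{g-d}(g)\ge \bigl(1+\frac12+\cdots+\frac1d-o(1)\bigr)g$.
\end{corollary}

For $k=g-1$, Theorem \ref{thm2} restricts any attempt to continue the uniformizations above. A Prym-Tyurin variety of exponent $m$ contains a curve of class $m\theta_{g-1}$, see \cite{Wel}. Hence the exponent of a Prym-Tyurin construction dominating $\cA_g$ is divisible by all primes up to $g-O(\sqrt g)$.

We do not determine $m_k(g)$ completely. At the small primes and in the last codimensions we have only the lower bound of Theorem \ref{thm2}. For small $g$ our bounds are weaker than those of \cite{ES}, and they say nothing about $m_6(7)$.

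Both theorems follow by specialization from the next statement. We call a positive integer $a$ \emph{admissible} if $3\nmid a$ and $12a$ is not of the form $\binom{2j}{j}$. Among any three consecutive integers, one is admissible.

\begin{theorem}\label{thm3}
Let $p$ be a prime, $d\ge1$, and let $a$ be admissible with $a^2>d(p+3)$. On a very general ppav of dimension $g=d(p+1)+6a$, the class of every $d$-dimensional subvariety is divisible by $p^d$.
\end{theorem}

The starting point of the proof is taken from \cite{EGFS1}. One degenerates $A$ over a polydisc, with monodromies of rank one given by vectors $u_s$, and extracts from a cycle a solution of a balancing equation over a group ring. In \cite{EGFS1, EGFS2, ES} the cycle is a curve and the $u_s$ form a regular matroid. Regularity is used there to deal with the main difficulty, namely that the cycle is defined only on an unknown cover $X$ of the base. We use cycles of any dimension, and $d$ copies of a non-regular configuration of $p+3$ vectors of rank $p+1$. For these the balancing equation is easy to analyze. However, the cover can now destroy the obstruction, and it does so for $(g,p)=(3,2),(4,3),(6,5)$.

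The main new idea is to use $6a$ further dimensions to make the cover harmless. We let the abelian part of the degeneration move in a compact Shimura variety $R$ of dimension $a^2$. If $R$ is in general position, then $X$ behaves over the polydisc like a fibration in homological degrees up to about $a^2$. It therefore has a homological section of degree one, whatever its degree over $\cA_g$. Since the dimension of $R$ is quadratic in $a$, this costs only $O(\sqrt g)$ dimensions. The proof does not use the results of \cite{EGFS1, EGFS2, ES}.

The paper is organized as follows. Section \ref{sec:config} contains the algebraic obstruction. In Section \ref{sec:deg} we describe the degeneration of a cycle and choose a model of $X$. The variety $R$ is constructed in Section \ref{sec:compact} and the section in Section \ref{sec:section}. The theorems are proved in Section \ref{sec:proof}.

\section{A configuration of $p+3$ vectors}\label{sec:config}

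\begin{num}
Fix a prime $p$. Let $\{\varphi_s\}_{s\in S_0}$ be the $p+3$ vectors
$$(0,1),\ (1,0),\ (1,1),\ \ldots,\ (1,p+1)\in\bZ^2.$$
Let $V_0$ be the quotient of $\bZ^{S_0}$ by $\{(\varphi_s\cdot y)_s: y\in\bZ^2\}$. It is a lattice of rank $p+1$, and we denote by $u_s\in V_0$ the images of the basis vectors. Any two of the $\varphi_s$ span $\bQ^2$, and any three span $\bF_p^2$. Dually, any $p+1$ of the $u_s$ form a basis of $V_0\otimes\bQ$, and any $p$ of them are independent modulo $p$.

Take $d$ copies $(S_i,V_i)$ of $(S_0,V_0)$ and set
$$S:=\bigsqcup_{i=1}^d S_i,\qquad V:=\bigoplus_{i=1}^d V_i,\qquad n:=|S|=d(p+3),\qquad r:=\operatorname{rk}V=d(p+1).$$
The $u_s$ embed $\Lambda:=V^\vee$ in $\bZ^S$. For $I\subset S$, let $V_I\subset V$ be the saturation of the span of $\{u_s\}_{s\in I}$, and put
$$W_I:=\bZ_p\otimes\bigotimes_{i=1}^d V_i/V_{I\cap S_i},\qquad W:=W_\emptyset .$$
The natural projection $\bigwedge^dV\to W_I$ factors through $\bigwedge^d(V/V_I)$. If $W_I\neq0$, then the vectors $\{u_s\}_{s\in I}$ are independent.
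\end{num}

\begin{num}\label{num:koszul}
Let $\cR:=\bZ_p[\bZ^S/\Lambda]$, with augmentation ideal $\fm$, and let $x_s\in\cR$ correspond to the $s$-th basis vector. The cellular chain complex of the cubical complex $\bR^S/\Lambda$ is the Koszul complex
$$K=\bigoplus_{J\subset S}\cR\, e_J,\qquad \partial e_J=\sum_{s\in J}\pm(x_s-1)\,e_{J\setminus s}.$$
Let $\Omega$ be the exterior algebra on symbols $\varepsilon_s$, with differential $\delta=\sum_s\varepsilon_s\wedge{}$. We give $e_J\varepsilon_I$ the degree $|J|-|I|$. The total complex $K\otimes\Omega\otimes W$ is acyclic, and it has the quotient complex
$$L:=\bigoplus_{I\subset J\subset S}\cR\, e_J\varepsilon_I\otimes W_I .$$
Let $s_0\in S_0$ be the index of $(1,0)$, and let $J_0\subset S$ consist of its $d$ copies. Choose a linear form on $V_0$ with value $1$ on $u_{s_0}$. Together with the augmentation, its $d$-th tensor power defines a map $\cR\otimes W\to\bZ_p$. Applying this map to the coefficient of $e_{J_0}\varepsilon_\emptyset$, we obtain a linear form $\mu$ on $L_d$, and likewise on $K_d\otimes W$. It vanishes on boundaries.
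\end{num}

\begin{proposition}\label{prop:algebra}
If $\Psi\in L_d$ is a cycle, then $\mu(\Psi)\in p^d\bZ_p$.
\end{proposition}

\begin{proof}
The pair $(L,\mu)$ is the $d$-th tensor power of the corresponding pair for $d=1$, and $L$ is a complex of free $\bZ_p$-modules. By the K\"unneth formula modulo torsion, we may assume $d=1$.

Fix $J$ with $2\le|J|\le p$ and write $W=W'\oplus\bigoplus_{s\in J}\bZ_pu_s$. The complex $\bigl(\bigoplus_{I\subset J}\varepsilon_IW_I,\delta\bigr)$ splits accordingly. In the summand for $W'$ the set $I$ runs over all subsets of $J$, and in the summand for $u_s$ it runs over all subsets of $J\setminus s\ne\emptyset$. Hence this complex has a contracting homotopy $H$.

Let $\Psi_j$ be the part of $\Psi$ with $|J|=j$. Then $\partial\Psi_1=0$ and $\delta\Psi_j=\pm\partial\Psi_{j+1}$. In particular $\delta\Psi_p\in\fm L$. Suppose that $\delta\Psi_j\in\fm^{p+1-j}L$ for some $2\le j\le p$. Subtracting the boundary of $\pm H\Psi_j$ changes only $\Psi_j$ and $\Psi_{j-1}$, and replaces $\Psi_j$ by $H\delta\Psi_j\in\fm^{p+1-j}L$. Afterwards $\delta\Psi_{j-1}\in\fm^{p+2-j}L$. By descending induction, we may assume $\delta\Psi_1\in\fm^pL$. This means that $\Psi_1\equiv\sum_s b_se_s\otimes u_s$ modulo $\fm^p$, for some $b_s\in\cR$. The augmentation of $b_{s_0}$ is $\mu(\Psi)$, and $\partial\Psi_1=0$ gives the balancing equation
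\begin{equation}\label{eq:balance}
\sum_{s}(x_s-1)\,b_s\otimes u_s\ \in\ \fm^{p+1}\otimes W.
\end{equation}

Embed $\cR$ in $\bQ_p[[y_1,y_2]]$ by $x_s\mapsto\exp(\varphi_s\cdot y)$. By \eqref{eq:balance} and the definition of $V_0$, there is a pair $F=(F_1,F_2)$ of polynomials of degree at most $p$ such that, for all $s$,
$$(x_s-1)\,b_s\equiv\varphi_s\cdot F \pmod{(y_1,y_2)^{p+1}}.$$
Thus $\varphi_s\cdot y$ divides $\varphi_s\cdot F$. The polynomial $y_1F_2-y_2F_1$ has degree at most $p+1$ and vanishes on $p+3$ lines, so it is zero. Therefore $F=\beta\cdot(y_1,y_2)$ for a polynomial $\beta$.

Divide the congruences for $(1,0)$ and $(0,1)$ by $y_1$ and $y_2$ respectively, and then set $y_2=0$ and $t=e^{y_1}-1$. If $b,b'\in\bZ_p[[t]]$ are the restrictions of the two corresponding $b_s$, we find $b'\equiv\beta$ and
$$b\equiv b'\cdot\frac{\log(1+t)}{t}\pmod{t^p}.$$
The coefficient of $t^{p-1}$ on the right lies in $\pm b'(0)/p+\bZ_p$. Hence $p$ divides $b'(0)=b(0)=\mu(\Psi)$.
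\end{proof}

\begin{corollary}\label{cor:algebra}
For $\emptyset\ne I\subset S$, let $B_I\in K_{d+|I|-1}\otimes W$. Assume that $\partial B_{\{s\}}=0$, and that $\partial B_I=\sum_{s\in I}\pm B_{I\setminus s}$ for $|I|\ge2$, with the simplicial signs. Assume also that for all $J\supset I$ the coefficient of $e_J$ in $B_I$ maps to zero in $\cR\otimes W_I$. Then $\mu(B_{\{s\}})\in p^d\bZ_p$.
\end{corollary}

\begin{proof}
With suitable signs, $\sum\pm B_I\varepsilon_I$ is a cycle in $K\otimes\Omega\otimes W$, hence the boundary of some $\Psi$. This cycle maps to zero in $L$, so the image of $\Psi$ in $L_d$ is a cycle. Comparing coefficients of $\varepsilon_s$, we see that the coefficient of $\varepsilon_\emptyset$ in $\Psi$ is homologous to $\pm B_{\{s\}}$. Now apply Proposition \ref{prop:algebra}.
\end{proof}

\section{Degenerations of cycles}\label{sec:deg}

From now on $p,d,a$ are as in Theorem \ref{thm3}. We put $c:=6a$, so that $g=r+c$.

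\begin{num}\label{num:cusp}
We refer to \cite[Chapters IV, VI]{FC} for the following facts. Let $\oA$ be a smooth projective toroidal compactification of the moduli space $\cA_g(3)$ with level $3$ structure. At a cusp of torus rank $r$, write a period matrix as
$$\begin{pmatrix} z& b^t\\ b&\tau\end{pmatrix},\qquad z\in\Sym^2V_\bC,\quad b\in\operatorname{Hom}(\Lambda,\bC^c),\quad \tau\in\mathfrak H_c .$$
These are coordinates on a torsor $\cP$, under a torus $T$ with Lie algebra $\Sym^2V_\bC$, over an abelian scheme over $\cA_c(3)$. The fan of $\oA$ consists of cones $\sigma$ of semipositive forms $Q\colon\Lambda_\bR\to V_\bR$. Let $T_\sigma\subset T$ be the subtorus spanned by $\sigma$. If $\sigma$ contains a definite form, then $\cP_\sigma:=\cP/T_\sigma$ is a finite \'etale cover of the corresponding stratum of $\oA$. A neighborhood of these strata in the torus embedding of $\cP$ maps to $\oA$ by a local isomorphism.

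The universal abelian variety also has a toroidal compactification. Over our cusp, its cones consist of pairs $(Q,\alpha)$ with $\alpha\in Q(\Lambda_\bR)$, taken modulo $\alpha\mapsto\alpha+Q\lambda$ for $\lambda\in\Lambda$.
\end{num}

\begin{num}
The forms $u_s^2$ are linearly independent. Indeed, in one block a combination with $j\ge1$ nonzero coefficients has rank at least $2\min(j,p+1)-j>0$. Thus
$$\fc:=\Bigl\{\sum_{s\in S}w_su_s^2:\ w_s\ge0\Bigr\}$$
is a simplicial cone of dimension $n$, with faces $\fc_I$ for $I\subset S$. The \emph{support} of a point or a cone in $\fc$ is the smallest $I$ such that it lies in $\fc_I$. A cone of the fan which lies in $\fc$ and has support $S$ is called \emph{interior}. It contains definite forms.

We refine the fan so that every cone of the barycentric subdivision of $\fc$ is a union of cones of the fan. Then the supports of the faces of any cone $\sigma\subset\fc$ of the fan are totally ordered by inclusion.
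\end{num}

\begin{num}\label{num:family}
Let $Z$ be a $d$-dimensional subvariety of a very general ppav, of class $m\theta_{g-d}$. We have to show that $p^d$ divides $m$. Spread $Z$ out over a generically finite cover $h\colon X\to\oA$ and take its closure in the compactified universal abelian variety. By weak semistable reduction \cite{AK}, after an alteration of $X$ and a modification of this closure, we obtain a proper toroidal equidimensional morphism $\cZ\to X$ with reduced fibres. These properties persist under pull-back when we modify the toroidal embedding $X$ or enlarge its boundary \cite[Section 6]{AK}.

We may therefore assume that the open stratum of $X$ is \'etale over $\cA_g(3)$. We write $X_\kappa$ for the stratum of a cone $\kappa$ of $X$, and $\pi$ for the map on cones induced by $h$. After subdividing both cone complexes as in \cite[Section 4]{AK}, we may assume that \emph{$\pi$ maps every cone onto a cone}.
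\end{num}

\begin{definition}
The \emph{level} $e(\kappa)$ is the codimension of $h(X_\kappa)$ in the stratum $\oA_{\pi(\kappa)}$.
\end{definition}

Since $\dim\kappa$ is the codimension of $X_\kappa$, we have
\begin{equation}\label{eq:level}
\dim\kappa\le\dim\pi(\kappa)+e(\kappa).
\end{equation}

\begin{lemma}\label{lem:model}
If $\kappa$ is a face of $\kappa'$, then $e(\kappa)\le e(\kappa')$. Moreover, one can choose $X$ and the fan so that, for $1\le e\le n$, the union of the strata of level at least $e$ is the full preimage of a closed subset $\Xi_e\subset\oA$.
\end{lemma}

\begin{proof}
Put $\sigma=\pi(\kappa)$ and $\sigma'=\pi(\kappa')$. The part of the closure $\overline X_\kappa$ lying over $\oA_{\sigma'}$ has codimension at least $\dim\sigma'-\dim\sigma$ in $\overline X_\kappa$. The fibre dimension of $h|_{\overline X_\kappa}$ can only go up under specialization. So the image of this part has codimension at least $\dim\sigma'-\dim\sigma$ in $h(\overline X_\kappa)$, which gives the first statement.

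It follows that the image $\Xi_e$ of the strata of level at least $e$ is closed. It has codimension at least $e$ in every stratum of $\oA$. Suppose that the second statement holds below $e$. Take a toroidal resolution of $X$, then a log resolution of $h^{-1}(\Xi_e)$ with centers over $\Xi_e$, and finally subdivide again so that cones map onto cones. The preimage of $\Xi_e$ is now a union of strata, all of level at least $e$.

Away from $\Xi_e$ we have only subdivided. There, a new stratum is a torus bundle over an old stratum $X_\kappa$. Because $\kappa$ maps onto $\pi(\kappa)$, its image is the full preimage of $h(X_\kappa)$ in the new stratum of the base, so its level is $e(\kappa)$. Thus the statement holds for $e$. It remains true for $e'<e$, since $\Xi_e\subset\Xi_{e'}$.
\end{proof}

We fix such a model and pull it back to the chart of \ref{num:cusp}, keeping the notation. In particular, if $\sigma=\pi(\kappa)$ is interior, then $X_\kappa$ is a smooth algebraic variety over $\cP_\sigma$. We call $\kappa$ \emph{vertical} if $\pi(q)\ne0$ for all $0\neq q\in\kappa$. Set $\bT:=\Lambda_\bR/\Lambda$. The next lemma is the tropicalization of $Z$ in families.

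\begin{lemma}\label{lem:trop}
Let $\kappa$ be a vertical cone over an interior cone. There are finitely many polyhedral cones $\nu$, each with a linear surjection $\nu\to\kappa$ whose general fibres $\nu_q$ are oriented $d$-dimensional polytopes, a linear map $\alpha\colon\nu\to V_\bR$, and an element $v_\nu\in\bigwedge^dV$, such that:
\begin{enumerate}
\item $\alpha(\nu_q)$ lies in the image of the form $\pi(q)$, for all $q\in\kappa$.
\item $v_\nu$ lies in the image under $\alpha$ of $\bigwedge^d\ker(\langle\nu\rangle\to\langle\kappa\rangle)$.
\item If $Q=\pi(q)$ is definite, then $\Gamma(q):=\sum_\nu Q^{-1}\alpha(\nu_q)\otimes v_\nu$ is a $d$-cycle on $\bT$ with coefficients in $\bigwedge^dV$. Its class is $\pm m\cdot\mathrm{id}\in\bigwedge^d\Lambda\otimes\bigwedge^dV$.
\end{enumerate}
Over a face of $\kappa$ which also lies over an interior cone, the $\nu$ whose fibres remain $d$-dimensional restrict to the data of that face, up to translation by $\Lambda$.
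\end{lemma}

\begin{proof}
Take the cones of $\cZ$ along the fibre over a point of $X_\kappa$. For $q$ in the relative interior of $\kappa$, their bounded fibres over $q$ form the dual complex $\Delta$ of that fibre. Let $\nu$ run over the cones which give the $d$-cells of $\Delta$. The map to the compactified universal abelian variety induces linear maps $(Q,\alpha)$ on these cones, and (1) holds by \ref{num:cusp}.

A nearby smooth fibre $Z'$ maps to $\Delta$. Over an interior point of a $d$-cell, the fibre of this map is the vanishing torus, whose first homology is the lattice in $\ker(\langle\nu\rangle\to\langle\kappa\rangle)$. Let $v_\nu$ be the class of this torus in the abelian variety $A'$ to which $Z'$ maps. Then (2) holds.

The $\Lambda$-cover of $A'$ extends to an unramified cover of the degeneration. Hence the classes in $H^1(\bT)\subset H^1(A')$ are pulled back to $Z'$ through $Z'\to\Delta\to\bT$, where the second map is $Q^{-1}\alpha$. For a cellular $d$-cochain $\phi$ on $\Delta$ and $\psi\in H^d(A')$, we have
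$$\int_{Z'}\phi\cup\psi=\pm\sum_\nu\phi(\nu_q)\,\psi(v_\nu).$$
Taking $\phi$ to be a coboundary shows that $\Gamma(q)$ is a cycle. Taking $\phi$ from $H^d(\bT)$ and using $[Z']=m\theta_{g-d}$ gives its class. The other $q$ in (3) follow by continuity. Finally, the strata of $\cZ$ of relative dimension zero are \'etale over the closed strata of $X$, because the fibres are reduced. This gives the compatibility with faces.
\end{proof}

\section{Compact families in the boundary}\label{sec:compact}

Set $D:=a^2$, so that $D\ge n+1$. In this section we prove the following general position statement.

\begin{proposition}\label{prop:transverse}
There is a smooth projective variety $R$ of dimension $D$ and a $T$-equivariant immersion $R\times T\to\cP$ with the following property. For every interior cone $\sigma$, every cone $\kappa$ with $\pi(\kappa)=\sigma$ and every $z\in T/T_\sigma$, the map $X_\kappa\to\cP_\sigma$ is transverse to $R\times\{z\}$ outside finitely many points of $R$.
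\end{proposition}

We obtain general position by changing a lattice, in the spirit of Pirola's use of isogenies \cite{Pir}. The stabilizer argument at the end is modeled on the one used for Ax--Lindemann theorems, see \cite{UY}.

\begin{num}\label{num:shimura}
Let $E$ be a sextic CM field whose Galois closure has group $(\bZ/2)^3\rtimes S_3$. Equip $H:=E^{2a}\cong\bQ^{2c}$ with a Hermitian form of signatures $(a,a)$, $(2a,0)$, $(2a,0)$, and with an associated symplectic form $\omega$. The special unitary group is anisotropic over $\bQ$. Its symmetric domain $\mathfrak D\subset\mathfrak H_c$ has dimension $D$, and its arithmetic quotients are compact.

Every endomorphism $f$ of a Hodge structure in $\mathfrak D$ commutes with $E$. Indeed, write $H_\bC=\bigoplus_{i=1}^3(H_i\oplus\overline H_i)$ according to the embeddings of $E$. We may assume that $H_2$ and $H_3$ have type $(-1,0)$. Then the components $H_2\to\overline H_2$ and $H_2\to\overline H_3$ of $f$ vanish. As $f$ is rational, so do all their Galois conjugates, and these are all the off-diagonal components.
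\end{num}

\begin{lemma}\label{lem:lattice}
For infinitely many primes $\ell$, there is a lattice $L_\ell\subset H$, self-dual for $\omega/\ell$, such that every $E$-linear endomorphism of $H$ preserving $L_\ell$ has only one eigenvalue modulo $\ell$.
\end{lemma}

\begin{proof}
Fix a lattice $L_0$ which is self-dual for $\omega$, and let $\ell$ be large and totally split in $E$. Under $\mathcal O_E$, the space $L_0/\ell L_0$ decomposes into six eigenspaces $U_1,U_2,U_3,U_1^\vee,U_2^\vee,U_3^\vee$, with $U_i\cong\bF_\ell^{2a}$. Consider the symmetric map $\bigoplus U_i\to\bigoplus U_i^\vee$ with matrix
$$\begin{pmatrix}1&1&1\\1&M&1\\1&1&M'\end{pmatrix},$$
where $M$ is diagonal with distinct entries and all entries of $M'$ equal $1$. Its graph is Lagrangian. Let $L_\ell\subset L_0$ be the preimage of the graph.

The graph projects onto each eigenspace, so $L_\ell$ generates $L_0$ over $\mathcal O_E$ at $\ell$. An endomorphism as in the statement therefore acts on $L_0/\ell L_0$, preserving the eigenspaces and the graph. The identity blocks force it to act by the same matrix on all six eigenspaces. This matrix commutes with $M$ and $M'$, hence it is a scalar.
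\end{proof}

\begin{num}\label{num:leaves}
We use the description of $\cP_\sigma$ as a mixed Shimura variety \cite{Pin1}. It is the quotient of $\cD=\mathfrak H_c\times\operatorname{Hom}(\Lambda,\bC^c)\times\operatorname{Lie}(T/T_\sigma)$ by an arithmetic subgroup of $G=\Sp(H)\ltimes N$. Here $N$ is a central extension of $H^r$ by $\Sym^2V_\bQ/\langle\sigma\rangle$, and its center is spanned by commutators. The group $G(\bC)$ acts transitively on a variety $\cD^\vee$ which contains $\cD$ as an open subset. Let $\cF$ be the $G(\bC)$-orbit of the Zariski closure of $\mathfrak D\times\{0\}\times\{0\}$ in $\cD^\vee$. We call its members \emph{leaves}.

The pairs $(x,F)\in\cD\times\cF$ with $x\in F$, taken modulo the arithmetic group, form an algebraic fibre bundle $\cP^\natural_\sigma\to\cP_\sigma$. It is associated to the flat principal $G(\bC)$-bundle on $\cP_\sigma$. We denote by $\psi$ the locally defined map $(x,F)\mapsto F$.

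For $\ell$ as in Lemma \ref{lem:lattice}, choose a symplectic basis of $L_\ell$. It maps a compact quotient of $\mathfrak D$ to $\cA_c(3)$. Over this quotient consider the torsion section $b=(e/\ell,e/\ell^2,\ldots,e/\ell^r)$, with $e\in L_\ell$ primitive. It is a translate of the zero section by an element of $N(\bQ)$, and the torsor $\cP$ is trivial along the zero section. On passing to a finite cover $R_\ell$ we thus obtain a $T$-equivariant immersion $R_\ell\times T\to\cP$. Each $R_\ell\times\{z\}\to\cP_\sigma$ is locally a leaf, so it lifts to $\cP_\sigma^\natural$. For every fixed $0\ne\lambda\in\Lambda$, the order of $b(\lambda)$ tends to infinity with $\ell$.
\end{num}

\begin{proof}[Proof of Proposition \ref{prop:transverse}]
We show that $R=R_\ell$ works for large $\ell$. There are finitely many $\kappa$, so we may fix one. Let $\mathrm{Tan}\subset\cP^\natural_\sigma$ be the constructible set of pairs $(x,F)$ such that $X_\kappa$ is not transverse to $F$ at some point over $x$. Since $G(\bC)$ is transitive on $\cD^\vee$, Sard's theorem shows that $\psi(\mathrm{Tan})$ has measure zero in $\cF$.

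Suppose that the statement fails for infinitely many $\ell$. For each of them, $\mathrm{Tan}$ contains an irreducible algebraic curve $C_\ell$ lying in the lift of some $R_\ell\times\{z\}$. Let $\overline Y$ be a minimal closed subvariety containing $C_\ell$ for infinitely many $\ell$. It is irreducible, and these curves are dense in it. Let $Y\subset\overline Y\cap\mathrm{Tan}$ be a smooth dense open subset on which $\psi$ has constant rank. Then $Y$ contains a dense open subset of $C_\ell$ for infinitely many $\ell$.

We claim that the monodromy group of $Y$ is Zariski dense in $G$. If the geometric generic abelian $c$-fold over $Y$ had an endomorphism outside $\bZ$, it would have one with two distinct eigenvalues. These stay distinct modulo large $\ell$, contradicting \ref{num:shimura} and Lemma \ref{lem:lattice}. So its endomorphism ring is $\bZ$. In that case the Mumford--Tate group is the full group of symplectic similitudes, unless $2c$ is a proper power or of the form $\binom{2j}j$, see \cite[Section 4]{Pin2}. Both are excluded, because $2c=12a$ with $a$ admissible. The connected monodromy group on $H$ is nontrivial and normal in the Mumford--Tate group \cite{And}, so it equals $\Sp(H)$.

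If the Zariski closure of the monodromy did not surject onto $\Sp(H)\ltimes H^r$, then for some $\lambda\ne0$ the section $b(\lambda)$ would define a split extension of local systems over $\bQ$. By the theorem of the fixed part \cite{And}, it would be torsion on $Y$. This contradicts the last sentence of \ref{num:leaves}. The center of $N$ is spanned by commutators, and the claim follows.

Let $\widetilde Y$ be a connected component of the preimage of $Y$ in $\cD\times\cF$. Let $\mathfrak g\subset\operatorname{Lie}G(\bC)$ consist of the elements whose vector fields on $\cF$ lie in the image of $d\psi$ at every point of $\widetilde Y$. This subspace is invariant under monodromy, so by the claim it is an ideal.

Take a connected component $\widetilde C\subset\widetilde Y$ of the preimage of one of the curves $C_\ell\cap Y$. It maps to a single point $F\in\cF$. As $\psi$ has constant rank, the germ at $F$ of the image of $\psi$ is the same at all points of $\widetilde C$. The stabilizer of $\widetilde C$ in the monodromy group therefore fixes $F$ and preserves this germ. These conditions can be tested on jets, so they hold for the Zariski closure of the stabilizer. That closure has positive-dimensional image in $\Sp(H)$, because the abelian $c$-fold varies along $C_\ell$. Its Lie algebra lies in $\mathfrak g$, by analytic continuation.

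Thus the ideal $\mathfrak g$ surjects onto $\mathfrak{sp}(H_\bC)$, and hence $\mathfrak g=\operatorname{Lie}G(\bC)$. Then $\psi|_{\widetilde Y}$ is a submersion, although its image has measure zero. This is a contradiction.
\end{proof}

\section{A section of degree one}\label{sec:section}

\begin{num}\label{num:logsmooth}
Consider the toric variety for $T$ defined by the cones of the fan contained in $\fc$. We write $O_\sigma=T/T_\sigma$ for its orbits. For a neighborhood $M$ of the interior orbits, Proposition \ref{prop:transverse} gives a map $R\times M\to\oA$. Let
$$h\colon X_R:=X\times_{\oA}(R\times M)\longrightarrow R\times M,$$
where $X_R$ has the log structure pulled back from $X$.

Suppose that $X_\kappa$ is transverse to $R\times\{z\}$ at some point. Since $\kappa$ maps onto $\sigma$, the log tangent space of $X$ and the tangent space of $R$ then span the log tangent space of $\oA$. So $X_R\to M$ is log smooth at this point, of relative dimension $D$. It is exact, because cones map onto cones. Let $B\subset R\times M$ be the image of the locus where $X_R\to M$ is not log smooth. It is closed, and \emph{its fibres over the interior orbits are finite}.

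We pass to the Kato--Nakayama spaces. By Nakayama and Ogus \cite{NO}, an exact log smooth morphism induces a topological submersion of these spaces. Its fibres are oriented manifolds whose boundary is the non-vertical locus. Away from $B$, this applies to $X_R\to M$. It applies equally to the map from each closed stratum of $X_R$ to the corresponding closed stratum of $M$.
\end{num}

\begin{num}\label{num:P}
Write our toric variety as a product of a torus and the toric variety of the subdivision of $\fc$ in its linear span. In the second factor take the non-negative real points of the interior orbits, and in the first take the point $1$. This gives a compact polyhedron $P$, which we lift to $M^{\log}$ by setting all angles to zero. It is the cell complex dual to the interior cones, and it has dimension at most $n-1$.

For a cone $\rho\subset\fc$ of the fan, let $P(\rho)\subset P$ be the part lying over $\overline O_\rho$. It is homotopy equivalent to the intersection of the open star of $\rho$ with the interior of $\fc$. Hence $P(\rho)$ is contractible, and so is $P=P(0)$.

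Let $\bX$ be the part of $X_R^{\log}$ lying over $P$, with the non-vertical points and the points over $B$ removed. Then $f\colon\bX\to P$ is a topological submersion whose fibres are non-empty oriented manifolds of dimension $2D$. For $\xi\in X_R^{\log}$, let $\kappa(\xi)$ be the cone of its stratum. If $\xi$ lies over $\overline O_\rho$, we put
$$e_\rho(\xi):=e\bigl(\kappa(\xi)\cap\pi^{-1}(\rho)\bigr).$$
By Lemma \ref{lem:model}, this function is upper semicontinuous. For a locally closed subset $Y\subset\bX$, set $\cK(Y):=Rf_!\bZ_Y[2D]$.
\end{num}

The next lemma is a statement of Lefschetz type.

\begin{lemma}\label{lem:lefschetz}
Let $0=\rho_0<\rho_1<\cdots<\rho_j=\rho$ be cones of the fan in $\fc$, and let $0\le d_i<n$. Let $Y\subset f^{-1}P(\rho)$ be defined by imposing, for each $i\ge1$, one of the two conditions $e_{\rho_i}\le d_i$ and $e_{\rho_i}>d_i$.
\begin{enumerate}
\item The sheaf $\mathcal H^{-i}\cK(Y)$ is constant on $P(\rho)$ for $i<n$.
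\item If the last condition is $e_\rho>d_j$, then $\mathcal H^{-i}\cK(Y)=0$ for $i\le d_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We say that a complex $\cG$ with complex constructible cohomology on an open subset of $R$ is \emph{small} if $\dim\supp\mathcal H^i\cG\le D-i$ for all $i$. Nearby cycles preserve this property, and a small complex has no cohomology above degree $D$ on a Stein open set, see \cite[Section 10.3]{KS} and \cite[Chapter 6]{Sch}.

Let $Y_i$ be the set of vertical points of $X_R^{\log}$ which lie over $\overline O_{\rho_i}$, do not lie over $B$, and satisfy the first $i$ conditions. Let $\cG^i:=Rh_!\bZ_{Y_i}$. For $t\in M^{\log}$, let $\cG^i_t$ be its restriction to $R\times\{t\}$. We claim that $\cG^i_t$ is small away from $B$.

If $t$ lies over the open orbit, then $Y_{0,t}\to R$ is \'etale, so $\cG^0_t$ is small. Suppose that $\cG^i_t$ is small for all $t$ over $O_{\rho_i}$. Away from $B$, the sheaf $\bZ_{Y_i}$ is built from finitely many constant sheaves on preimages of closed strata whose cones lie over faces of $\rho_i$. By \ref{num:logsmooth}, each of these sets is submersive over the part of $M^{\log}$ above $\overline O_{\rho_i}$. Since $h$ is proper, for any $t$ over $\overline O_{\rho_i}$ the complex $\cG^i_t$ is the complex of nearby cycles of $\cG^i$ along a monomial arc coming from $O_{\rho_i}$. So it is small. Next, for $t$ over $O_{\rho_{i+1}}$, Lemma \ref{lem:model} shows that $\cG^{i+1}_t$ is obtained from $\cG^i_t$ by restricting to $\Xi_{d_{i+1}+1}$ or to its complement, and extending by zero. It is again small. This proves the claim by induction.

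Put $\cG:=\cG^j$ and let $t\in P(\rho)$. The fibre $B_t$ is finite and $\cG_t$ vanishes there, so $\cG_t$ is small on all of $R$. Let $t'$ tend to $t$ along a subanalytic path in $P(\rho)$. By the submersivity used above, the vanishing cycles of $\cG$ along this path are supported on $B_t$. The cone of the map $R\Gamma(R,\cG_t)\to R\Gamma(R,\cG_{t'})$ is therefore a finite sum of complexes $R\Gamma(U,\cG_{t'})$, with $U$ a small ball. These lie in degrees at most $D$. Hence the constructible sheaf $R^kf_!\bZ_Y$ is locally constant on $P(\rho)$ for $k\ge D+2$. Since $2D-(n-1)\ge D+2$ and $P(\rho)$ is contractible, this proves (1).

In case (2), the complex $\cG_t$ is supported on the images of strata of level larger than $d_j$. By transversality, these meet $R\times\{t\}$ in dimension at most $D-d_j-1$. A small complex with such a support has no cohomology above degree $2D-d_j-1$.
\end{proof}

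For a nonzero cone $\rho\subset\fc$ of the fan, put $\delta(\rho):=|\supp\rho|-\dim\rho$. We define
$$Z_\rho:=\{\xi\in f^{-1}P(\rho):\ e_\rho(\xi)>\delta(\rho)\},\qquad \bU:=\bX\setminus\bigcup_\rho Z_\rho .$$
The set $\bU$ is open in $\bX$. By \eqref{eq:level}, it has the following property:
\begin{equation}\label{eq:thin}
\dim\kappa_0\le|\supp\pi(\kappa_0)|\quad\text{for all $\xi\in\bU$ and all faces $\kappa_0$ of $\kappa(\xi)$.}
\end{equation}

\begin{proposition}\label{prop:section}
The trace map $\cK(\bU)\to\bZ_P$ has a right inverse in the derived category of sheaves on $P$.
\end{proposition}

\begin{proof}
We look for a class of trace $1$ in $H^0(P,\cK(\bU))$. By Lemma \ref{lem:lefschetz} with $j=0$, the sheaves $\mathcal H^{-i}\cK(\bX)$ are constant for $i<n$. As $P$ is contractible of dimension less than $n$, we get $H^0(P,\cK(\bX))=H_0(\bX_t,\bZ)$. This group contains a class of trace $1$.

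We remove the closed sets $Z_\rho$ one at a time, in order of increasing $|\supp\rho|$ and, for equal $|\supp\rho|$, of decreasing $\dim\rho$. Let $\bU'$ be the open set reached just before removing $Z_\rho$. To lift our class from $\bU'$ to $\bU'\setminus Z_\rho$, it suffices to prove
\begin{equation}\label{eq:vanish}
H^0\bigl(P,\cK(\bU'\cap Z_\rho)\bigr)=0 .
\end{equation}

Let $I=\supp\rho$, and let $P'\subset P(\rho)$ be the union of the $P(\rho')$ with $\rho<\rho'\subset\fc_I$. Over such a $P(\rho')$ we have $Z_\rho\subset Z_{\rho'}$, since $e_\rho\le e_{\rho'}$ and $\delta(\rho)>\delta(\rho')$. So $\bU'\cap Z_\rho$ is empty over $P'$.

A point of $P(\rho)\setminus P'$ lies in an orbit $O_\sigma$ with $\sigma\cap\fc_I=\rho$. The supports of the faces of $\sigma$ are totally ordered, so the faces already treated are exactly the nonzero faces of $\rho$ with support $J\subsetneq I$. As above, the condition for such a face follows from the condition for $\rho\cap\fc_J$, and the cones $\rho\cap\fc_J$ form a chain. Thus, over $P(\rho)\setminus P'$, the set $\bU'\cap Z_\rho$ agrees with a set $Y$ as in Lemma \ref{lem:lefschetz}(2), with $d_j=\delta(\rho)$.

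The group in \eqref{eq:vanish} is therefore built from subquotients of the groups
$$H^i\bigl(P(\rho),P';\ \mathcal H^{-i}\cK(Y)\bigr),\qquad \delta(\rho)<i<n,$$
and the coefficients are constant. The space $P'$ is covered by the contractible sets $P(\rho')$, whose non-empty intersections are again of this form. It has the homotopy type of the order complex of the cones $\rho'$, which has dimension at most $\delta(\rho)-1$ and is empty if $\delta(\rho)=0$. Since $P(\rho)$ is contractible, all these groups vanish.
\end{proof}

\section{The divisibility of algebraic classes}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm3}}
We construct elements $B_I$ as in Corollary \ref{cor:algebra} with $\mu(B_{\{s\}})=\pm m$.

\begin{num}\label{num:chains}
For $\emptyset\ne I\subset S$, let $P_I$ be the union of the $P(\rho)$ with $0\ne\rho\subset\fc_I$. It has the homotopy type of the order complex of these cones, which subdivides a simplex. So $P_I$ is contractible. By induction on $|I|$, we find integral chains $\gamma_I$ of dimension $|I|-1$ in $P_I$ such that $\gamma_{\{s\}}$ is a point and $\partial\gamma_I=\sum_{s\in I}\pm\gamma_{I\setminus s}$.

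This system lifts to $\bU$. Indeed, it is a class in $H^0(P,\mathcal C)$, where $\mathcal C$ is the total complex formed from the sheaves of subanalytic chains on the $P_I$ and their inclusions. For $f\colon\bU\to P$, the complex $Rf_!f^!\mathcal C=\cK(\bU)\otimes^{L}\mathcal C$ computes the analogous systems of compact chains on the sets $f^{-1}(P_I)$. By Proposition \ref{prop:section}, its map to $\mathcal C$ has a right inverse. We obtain compact subanalytic chains $\zeta_I$ of dimension $|I|-1$ in $\bU\cap f^{-1}(P_I)$ with
\begin{equation}\label{eq:zeta}
\deg\zeta_{\{s\}}=1,\qquad \partial\zeta_I=\sum_{s\in I}\pm\zeta_{I\setminus s}.
\end{equation}
\end{num}

For $\eta\in\bR^S$ and $I\subset S$, define the \emph{wall}
$$\bT_I:=\{y\in\bT\subset\bR^S/\Lambda:\ y_s\equiv\eta_s \bmod\bZ\ \text{ for all } s\in I\}.$$
We normalize the points $q$ of a vertical cone by $\sum w_s=1$, where $\pi(q)=\sum w_su_s^2$. The normalized points form a compact polytope.

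\begin{lemma}\label{lem:walls}
For almost all $\eta$ the following holds. Let $\kappa=\kappa(\xi)$ with $\xi\in\bU$, let $I\ne\emptyset$, and let $\nu$ be a cone from Lemma \ref{lem:trop} such that $v_\nu$ has nonzero image in $W_I$. If $q\in\kappa$ is normalized and close enough to the face $\kappa\cap\pi^{-1}(\fc_I)$, and if $Q=\pi(q)$ is definite, then $Q^{-1}\alpha(\nu_q)$ does not meet $\bT_I$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails. Then there are points $\tilde q\in\nu$, lying over normalized points $q$, such that $y=Q^{-1}\alpha(\tilde q)\in\bT_I$, and converging to a point $\tilde q_0$ over some $q_0\in\pi^{-1}(\fc_I)$. Let $J\subset I$ be the support of $\pi(q_0)$.

By Lemma \ref{lem:trop}(1), the generators of $\nu$ map to pairs $(Q_i,Q_i\lambda_i)$ with $\lambda_i\in\Lambda_\bR$. Write $(Q,Qy)=\sum t_i(Q_i,Q_i\lambda_i)$, where the $t_i\ge0$ are bounded. The Cauchy--Schwarz inequality gives
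$$\sum_sw_sy_s^2=Q(y,y)\le\sum_i t_i\,Q_i(\lambda_i,\lambda_i),$$
so the left side is bounded. Hence $w_sy_s\to0$ for $s\notin J$. Now $\alpha(\tilde q)=\sum_s w_sy_su_s$, and the $u_s$ with $s\in J$ are independent because $W_I\ne0$. It follows that $(y_s)_{s\in J}$ converges to the unique solution $y^0$ of
$$\alpha(\tilde q_0)=\sum_{s\in J}w_s(q_0)\,y_s^0\,u_s .$$
In particular $y^0_s\equiv\eta_s$ modulo $\bZ$ for all $s\in J$.

Let $\nu_0$ and $\kappa_0$ be the smallest faces containing $\tilde q_0$ and $q_0$. Then $\nu_0$ maps into $\kappa_0$, and $\alpha(\nu_0)\subset V_J\otimes\bR$. If $\alpha$ were nonzero on $\ker(\langle\nu_0\rangle\to\langle\kappa\rangle)$, then by Lemma \ref{lem:trop}(2) the element $v_\nu$ would vanish in $\bigwedge^d(V/V_J)$, hence in $W_I$. Therefore $\alpha|_{\nu_0}$ factors through $\kappa_0$, and $y^0$ is a semialgebraic function of the normalized point $q_0\in\kappa_0$. By \eqref{eq:thin}, these points form a set of dimension at most $|J|-1$. So $(\eta_s)_{s\in J}$ lies in a subset of measure zero of $\bR^J$ which depends only on $\nu_0$. There are finitely many faces $\nu_0$, and the lemma follows.
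\end{proof}

\begin{num}
Fix such an $\eta$. Triangulate the union of the supports of the $\zeta_I$ compatibly with these chains and with the strata, and pass to the barycentric subdivision. The cones $\kappa(\xi)$ of the vertices $\xi$ of any simplex are then faces of the largest among them. For small $\epsilon>0$, send a vertex $\xi$ to the normalization of
$$\sum_v\epsilon^{|\supp\pi(v)|}\,v\ \in\ \kappa(\xi),$$
where $v$ runs over the primitive generators of the rays of $\kappa(\xi)$. Extend this affinely to each simplex. For all points $q$ so obtained, $\pi(q)$ is definite.

If $\xi$ lies over $P_I$, then some ray of $\kappa(\xi)$ lies over $\fc_I$. Since supports are totally ordered, so do all rays of smallest support. Thus, as $\epsilon\to0$, the image of each simplex of $\zeta_I$ approaches the face over $\fc_I$ of the cone which contains it. We fix $\epsilon$ so small that Lemma \ref{lem:walls} applies to all its points.

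Let $q$ move over the image of $\zeta_I$. The cycles $\Gamma(q)$ sweep out a semialgebraic chain $\Gamma_I$ of dimension $d+|I|-1$ on $\bT$, whose coefficients we project from $\bigwedge^dV$ to $W$. By Lemma \ref{lem:trop} and \eqref{eq:zeta}, we have $\partial\Gamma_I=\sum_{s\in I}\pm\Gamma_{I\setminus s}$ for $|I|\ge2$, and $\Gamma_{\{s\}}$ is a cycle whose class is the image of $\pm m\cdot\mathrm{id}$. By Lemma \ref{lem:walls}, the cells of $\Gamma_I$ whose coefficient is nonzero in $W_I$ do not meet $\bT_I$.

By compactness, this last property survives a small change of $\eta$. We may therefore assume that all our chains are in general position with respect to the hyperplanes $y_s\in\eta_s+\bZ$. These hyperplanes cut $\bR^S/\Lambda$ into cells which are dual to the cubes of \ref{num:koszul}. Taking intersection numbers with these cells commutes with boundaries, and turns $\Gamma_I$ into an element $B_I\in K_{d+|I|-1}\otimes W$.

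For $J\supset I$, the coefficient of $e_J$ in $B_I$ comes from points of $\bT_J\subset\bT_I$. So it maps to zero in $\cR\otimes W_I$. The augmentation of the coefficient of $e_{J_0}$ in $B_{\{s\}}$ is
$$\int_{\Gamma_{\{s\}}}\ \bigwedge_{j\in J_0}dy_j\ =\ \pm\, m\bigotimes_{j\in J_0}u_j .$$
Thus $\mu(B_{\{s\}})=\pm m$, and Corollary \ref{cor:algebra} shows that $p^d$ divides $m$. This proves Theorem \ref{thm3}. \hfill$\Box$
\end{num}

\subsection{Other dimensions and codimensions}
As in \cite{EGFS1, ES}, one specializes to the product of a very general ppav with an elliptic curve, and then either restricts a cycle to the first factor or pushes it forward. Repeating this gives
\begin{equation}\label{eq:special}
m_{k'}(g')\ \text{ divides }\ m_k(g)\qquad\text{whenever } k'\le k\ \text{ and }\ g'-k'\le g-k .
\end{equation}
Let $d\ge1$ with $dp\le k$. Then $d(p+3)\le 5k/2$, so the least admissible $a$ with $a^2>d(p+3)$ satisfies
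\begin{equation}\label{eq:a}
6a\le 6\sqrt{5k/2+1}+18\le10\sqrt k+24 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $d$ be the minimum in the statement. We may assume $d\ge1$. Put $k'=dp+6a$ and $g'=k'+d$. By \eqref{eq:a} we have $k'\le k$, and $g'-k'=d\le g-k$. Now apply Theorem \ref{thm3} and \eqref{eq:special}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $p$ be a prime with $w<p\le k$. Then $p^2>k$, so $v_p(k!)=\lfloor k/p\rfloor=:d$, and $d\le\sqrt k$. Put $g'=d(p+1)+6a$. By \eqref{eq:a} we have $6a<p$, so the integer factor in
$$[\Theta]^{6a}\cdot\theta_{dp}=(dp+1)\cdots(dp+6a)\cdot\theta_{dp+6a}$$
is prime to $p$. Theorem \ref{thm3} therefore shows that $p^d$ divides $m_{dp}(g')$. Since $dp\le k$ and $g'-dp=d+6a\le w\le g-k$, it follows from \eqref{eq:special} that $p^d$ divides $m_k(g)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Put $k_1:=k-10\sqrt k-24$. If $g-k\ge k^\alpha$, then Theorem \ref{thm2} and Mertens' estimate give
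$$\log m_k(g)\ge\sum_{k^{1-\alpha}<p\le k_1}\Bigl\lfloor\frac{k_1}p\Bigr\rfloor\log p=\alpha k\log k-O(k).$$
If $g-k=d$, then Theorem \ref{thm2} gives $\log m_k(g)\ge\sum_{j=1}^d\sum_{p\le k_1/j}\log p$, and we conclude by the prime number theorem.
\end{proof}

\end{document}
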